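\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\title{Two counterexamples to the Lagrangian flux conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every $n\geq 3$, a closed Lagrangian submanifold of $\C^n$ with vanishing Maslov class whose Hamiltonian orbit is not closed. The construction can be carried out in a small ball on any closed Lagrangian of dimension at least three. Thus the unobstructedness hypothesis cannot be removed from Ono's theorem on the Lagrangian flux conjecture. We also construct a Lagrangian in a closed K\"ahler manifold whose first homology injects into that of the ambient manifold and whose flux group is dense. This answers in the negative the question of whether Lagrangian flux groups are discrete.
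\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A consequence of Chekanov's classification}\label{sec:ch}
Let $T(a_1,a_2,a_3)\subset\C^3$ be the product of three circles enclosing areas $a_1,a_2,a_3$. Chekanov \cite{Ch} showed that the Hamiltonian isotopy class of such a torus determines, and is determined by, the least of the $a_i$, its multiplicity, and the group generated by the differences $a_i-a_j$. Take $b,c>0$ with irrational ratio. The Euclidean algorithm produces positive generators $b_k,c_k$ of $\Z b+\Z c$ that tend to zero. So the tori $T(1,1+b_k,1+c_k)$ lie in a single Hamiltonian orbit, while their limit $T(1,1,1)$ lies in another.

This contrasts with the flux conjecture, proved by Ono \cite{On06}: the Hamiltonian group of a closed symplectic manifold is $C^1$-closed in the identity component of the symplectomorphism group. Let $(X,\omega)$ be a symplectic manifold, and let $L\subset X$ be a closed connected Lagrangian submanifold. Write $\Ham(X)$ for the group generated by compactly supported Hamiltonians and $\Orb(L)$ for the orbit of $L$. The \textbf{Lagrangian flux conjecture} for $L$ is the assertion that $\Orb(L)$ is $C^1$-closed among the Lagrangians that are Lagrangian isotopic to $L$. The question of when it holds goes back to \cite{On08}.

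Chekanov's example has been transplanted to all symplectic manifolds of dimension at least six \cite{ACLS}, and there are related examples in dimension four \cite{CS,BK}. These examples are tori that bound disks of Maslov index $2$. Each of two natural hypotheses excludes them: that the Maslov class vanishes, and that $H_1(L;\R)$ injects into $H_1(X;\R)$. Partial positive results are known under both. We show that neither hypothesis suffices. In both cases the conjecture fails in the following strong form.

\begin{df}
A closed Lagrangian $L$ has \textbf{dense flux} if there is a smooth Lagrangian isotopy $L_s$, $|s|<\delta$, with $L_0=L$, such that the set
\[
\{s\mid L_s\in\Orb(L)\}
\]
is countable and dense in $(-\delta,\delta)$.
\end{df}

The orbit of such a Lagrangian is not even locally closed in the $C^\infty$ topology. In particular, it is closed in neither the $C^1$ topology nor the Hausdorff topology.

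\subsection{The Maslov zero case}
Let $\mu_L:H_2(X,L;\Z)\to\Z$ denote the Maslov class. Ono \cite{On08} proved the Lagrangian flux conjecture when the Maslov class vanishes and $L$ is unobstructed in the sense of Fukaya, Oh, Ohta and Ono. The second hypothesis is what makes Floer cohomology available. To our knowledge, it has remained open whether it is needed.

\begin{tm}\label{tm:A}
For every $n\geq3$ there is a closed Lagrangian $L\subset\C^n$ with vanishing Maslov class and dense flux. For $n=3$ it is diffeomorphic to $Q=T^3\#(S^1\times S^2)$, and for $n>3$ to $S^{n-3}\times Q$.
\end{tm}

The range of dimensions is optimal, because no closed Lagrangian in $\C$ or $\C^2$ has vanishing Maslov class. The only non-elementary case of this fact is that of the torus, for which see \cite{Vi}.

The same phenomenon occurs near any Lagrangian.

\begin{tm}\label{tm:B}
Suppose $\dim X\geq6$. Let $M\subset X$ be a closed connected Lagrangian and let $U\subset X$ be an open set that meets $M$. There is a closed connected Lagrangian $L\subset X$ with dense flux such that $L\setminus U=M\setminus U$ and such that $\mu_L$ and $\mu_M$ have the same image.
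\end{tm}

Taking $U$ to be a ball, we obtain a Maslov zero counterexample in the homology class of every Maslov zero Lagrangian of dimension at least three. This applies, for example, to special Lagrangians in closed Calabi--Yau manifolds.

\subsection{The case of trivial monodromy}
The \textbf{flux} of a Lagrangian isotopy starting at $L$ is the class in $H^1(L;\R)$ that assigns to a $1$-cycle the symplectic area it sweeps out. Let $\mathcal F(L)$ be the set of fluxes of Lagrangian loops based at $L$.

Suppose $H_1(L;\R)\to H_1(X;\R)$ is injective, as it is for the diagonal in a product. Then loops act trivially on $H_1(L;\R)$, and $\mathcal F(L)$ is a group, the \textbf{Lagrangian flux group}. Solomon \cite[Section 6]{So} showed that $\Orb(L)$ is $C^1$-closed if this group is discrete, and raised the question of its discreteness. Brendel, Chass\'e and Leclercq \cite{BCL} recently proved discreteness when $L$ is weakly exact, when $L$ is a non-displaceable torus, and when $X$ is monotone on $H_2(X;\Z)$. In general the answer is negative.

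\begin{tm}\label{tm:C}
Let $k\geq1$ and $A>1$. Let
\[
X=(T^2)^k\times\C P^1\times\C P^2,
\]
where each $T^2$ and $\C P^1$ have area $1$, and a line in $\C P^2$ has area $A$. There is a Lagrangian $L\cong T^k\times S^3$ in $X$ such that $H_1(L;\Z)\to H_1(X;\Z)$ is injective and
\[
\mathcal F(L)=(\Z+2A\Z)^k\subset\R^k=H^1(L;\R).
\]
If $A$ is irrational, this group is dense and $L$ has dense flux.
\end{tm}

We do not know whether the conjecture can fail when the two hypotheses are imposed together.

\subsection{Idea of the proof}
Both constructions use the simple connectivity of $SU(3)$. A loop in $SU(3)$, traversed as an invariant function increases, defines a symplectomorphism. A contraction of the loop shows that this symplectomorphism is Hamiltonian. Maps of this kind appear in \cite{Ch}, and Entov and Polterovich \cite{EP} use them to stably displace moment map fibers. For Theorem~\ref{tm:C} we apply such a map to the product of a torus with the Lagrangian sphere of \cite{ALP}.

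For Theorem~\ref{tm:A} with $n=3$, we apply it to the Harvey--Lawson cone \cite{HL}, whose link is a torus $T$. We obtain Hamiltonian diffeomorphisms that preserve the cone and twist it once along either of two generators $c_1,c_2$ of $H_1(T)$. Suppose a long piece of the cone is part of a closed Lagrangian in which $T$ does not separate. Deform this Lagrangian with flux $b_j$ along $c_j$. Then the $j$th twist changes the flux along a loop that crosses $T$ by $b_j$. If $b_1/b_2$ is irrational, these changes generate a dense group.

There are two difficulties. First, since $T$ does not separate, the Lagrangian passes a second time through the spherical shell in which the twisting takes place, and the second passage must not be twisted. A dimension count leaves room for it. Second, no weakly exact Lagrangian has such twists \cite{HLL}, yet we must close up the Lagrangian without creating a Maslov class. For this we use the $h$-principle of Eliashberg and Murphy \cite{EM}, along with the filling behind the Maslov zero $S^1\times S^2$ of Ekholm, Eliashberg, Murphy and Smith \cite{EEMS}. Only the existence form of this $h$-principle is needed, because the twists are explicit.

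Section~\ref{sec:prelim} fixes conventions and states the results we quote. Section~\ref{sec:gauge} constructs the twists. Sections~\ref{sec:cob} and~\ref{sec:fill} provide the pieces that close up the cone. Section~\ref{sec:flux} passes from twists to dense flux. Theorems~\ref{tm:A} and~\ref{tm:B} are proved in Section~\ref{sec:proof}, and Theorem~\ref{tm:C} in Section~\ref{sec:calc}.

\section{Preliminaries on gradings and loose Legendrians}\label{sec:prelim}

We identify $\C^n$ with $T^*\R^n$ by $z=q+ip$, and take $\omega=\sum dq_j\wedge dp_j$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$.

\begin{df}
A \textbf{grading} of a Lagrangian immersion $f:L\to\C^n$ is a continuous function $\theta:L\to\R$ such that
\[
\det\nolimits_\C(df(v_1),\ldots,df(v_n))\in e^{i\theta(x)}\R
\]
for every basis $v_1,\ldots,v_n$ of $T_xL$.
\end{df}

A grading exists if and only if the Maslov class vanishes. It orients $L$: the positive bases are those with determinant in $e^{i\theta}\R_{>0}$.

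Let $(\Pi_+,\theta_+)$ and $(\Pi_-,\theta_-)$ be transverse graded Lagrangian planes. There are an orthonormal basis $v_j$ of $\Pi_+$ and angles $\vartheta_j\in(0,\pi)$ such that the vectors $e^{i\vartheta_j}v_j$ span $\Pi_-$. The \textbf{index} of the ordered pair is the integer
\[
\frac1\pi\Bigl(\theta_+-\theta_-+\sum_j\vartheta_j\Bigr).
\]
It is constant in continuous families of transverse graded pairs. A symplectic embedding into $\C^n$ of a contractible open subset of $\C^n$ transports gradings and preserves indices. See \cite{Se}.

The next lemma is the graded form \cite{Se} of Polterovich's surgery \cite{Po}.

\begin{lm}\label{lm:surg}
Consider a graded Lagrangian immersion in $\C^3$ with a transverse double point whose branches, in some order, have index $1$. Inside an arbitrarily small ball, the two branches can be replaced by an embedded Lagrangian handle $[0,1]\times S^2$ so that the result admits a grading.
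\end{lm}
\begin{proof}
Choose a Darboux chart in which the branches are $\R^3$ and $i\R^3$. Normalize the grading to be $0$ on $\R^3$. As the index is $1$, the grading is $\pi/2$ on $i\R^3$.

Let $\gamma$ be the curve in $\C$ that comes in along the positive real axis, rounds off the corner by a small convex arc in the open first quadrant, and leaves along the positive imaginary axis. The handle is $\{\gamma(s)v\mid v\in S^2\subset\R^3\}$. Its tangent planes have phase $\arg\gamma'+2\arg\gamma$ modulo $\pi$. Along $\gamma$ the first term decreases by $\pi/2$ and the second increases by $\pi$. The total change is $\pi/2$, so the grading extends over the handle.
\end{proof}

We regard $\C^3\setminus\{0\}$ as the symplectization of the standard contact sphere $S^5$. The \textbf{cone} over $\Lambda\subset S^5$ is $\R_{>0}\cdot\Lambda$. A grading of a Legendrian $\Lambda$ is a grading of its cone. It orients the cone, and hence $\Lambda$, with the radial direction taken first.

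The \textbf{stabilization} of a Legendrian surface is defined in a chart where its front has a cusp edge, by pushing the lower sheet up through the upper sheet over a disk. It can be performed near any point, and it preserves the Legendrian regular homotopy class. A stabilized Legendrian is \textbf{loose} in any open set that contains it and the chart. See \cite{Mu} and \cite[Section 2]{EEMS}. We use looseness only through the following theorem.

\begin{tm}[{\cite[Theorem 2.3]{EM}}]\label{tm:EM}
Let $f$ be a proper exact self-transverse Lagrangian immersion of a connected $3$-manifold into $\C^3\setminus\{0\}$. Suppose that near $0$ and near infinity, $f$ parametrizes the cones over closed embedded Legendrians $\Lambda_-$ and $\Lambda_+$ respectively, where $\Lambda_+$ may be empty. Suppose that $f$ has an even number of double points, and that some component of $\Lambda_-$ is loose in the complement of the others. Then $f$ is connected to an embedding by a compactly supported Lagrangian regular homotopy.
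\end{tm}

In \cite{EM} the target is any simply connected Liouville manifold with a negative end, and in dimension six the complement of the image is required to have infinite Gromov width. That holds here, because the complement contains an open cone minus a bounded set, and so contains round balls of every radius.

\section{Gauge transformations}\label{sec:gauge}

Let $SU(3)$ act on a symplectic manifold $Y$ with an equivariant moment map. For $\xi\in\mathfrak{su}(3)$, let $m_\xi$ be the component of the moment map that generates $\exp(t\xi)$. Equivariance means
\begin{equation}\label{eq:equiv}
m_\xi(gy)=m_{g^{-1}\xi g}(y).
\end{equation}
Let $I$ be $\R$ or $\R/\Z$, and let $f:Y\to I$ be an invariant function whose flow $\psi^a$ is complete. This flow commutes with the action and preserves $f$ and each $m_\xi$.

\begin{lm}\label{lm:gauge}
Let $g_s:I\to SU(3)$, $s\in[0,1]$, be a smooth family with $g_0\equiv1$. Put $\eta_s=(\partial_sg_s)g_s^{-1}$ and $\zeta_s=g_s^{-1}g_s'$, where the prime denotes the derivative on $I$. Then the Hamiltonian
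\[
K_s(y)=m_{\eta_s(f(y))}(y)
\]
generates the isotopy
\begin{equation}\label{eq:flow}
\Phi_s(y)=g_s(f(y))\,\psi^{a_s(y)}(y),\qquad a_s(y)=m_{\zeta_s(f(y))}(y).
\end{equation}
\end{lm}
\begin{proof}
Fix $y$ and write $t=f(y)$ and $w=\Phi_s(y)$. Then $f(w)=t$. At the point $w$ we have
\[
X_{K_s}=X_{m_{\eta_s(t)}}+m_{\eta_s'(t)}(w)X_f,\qquad
\partial_s\Phi_s(y)=X_{m_{\eta_s(t)}}+\partial_sa_s(y)X_f.
\]
Differentiation gives $\partial_s\zeta_s=g_s^{-1}\eta_s'g_s$. By \eqref{eq:equiv} and the invariance of the moment map under $\psi$, it follows that $\partial_sa_s(y)=m_{\eta_s'(t)}(w)$. Finally, $\Phi_0$ is the identity.
\end{proof}

Define $\iota:\R^2/\Z^2\to S^5$ by
\[
\iota(x)=\tfrac1{\sqrt3}\bigl(e^{2\pi ix_1},e^{2\pi ix_2},e^{-2\pi i(x_1+x_2)}\bigr),
\]
and let $T$ be its image. Put
\[
\xi_1=2\pi i\diag(1,0,-1),\qquad\xi_2=2\pi i\diag(0,1,-1).
\]
Then $\exp(t\xi_j)\iota(x)=\iota(x+te_j)$. On $\C^3$ we have $m_\xi(z)=\frac12\omega(z,\xi z)$, which is the value of the standard Liouville form on the vector $\xi z$. Since $m_{\xi_j}=\pi(|z_j|^2-|z_3|^2)$ vanishes on $T$, the torus $T$ is Legendrian. On its cone, $\det(z,\xi_1z,\xi_2z)$ is a constant multiple of the positive number $z_1z_2z_3$. So $T$ has a constant grading.

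\begin{pr}\label{pr:twist}
There are a non-empty open set $B\subset S^5$ disjoint from $T$, a number $R>1$, and a smooth function $b$ with $b(r)=0$ for $r\leq1$ and $b(r)=1$ for $r\geq R$, such that the following holds. For $j=1,2$, there is a Hamiltonian supported in $\{1\leq|z|\leq R\}$ whose time one map $\phi_j$ is the identity on the cone over $B$ and satisfies
\begin{equation}\label{eq:twist}
\phi_j(r\iota(x))=r\iota(x+b(r)e_j).
\end{equation}
\end{pr}
\begin{proof}
Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Since $SU(3)$ is simply connected, there are smooth families $g^j_s:\R\to SU(3)$ with
\[
g^j_0\equiv1,\qquad g^j_1(t)=\exp(\beta(t)\xi_j),\qquad g^j_s(t)=1\ \text{ for }t\notin(0,1).
\]
The set
\[
Z=\{g^j_s(t)z\mid j=1,2,\ s,t\in[0,1],\ z\in T\}\subset S^5
\]
contains $T$ and is a smooth image of a compact $4$-manifold with corners. So it is compact and has measure zero. Choose a non-empty open set $B$ with closure disjoint from $Z$. Choose a smooth function $\kappa$ on $S^5$ that vanishes on $B$ and equals $1$ on an open neighborhood $V$ of $Z$.

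Apply Lemma~\ref{lm:gauge} to $g^j_s$, with $Y=\C^3\setminus\{0\}$ and $f(z)=\epsilon\log|z|^2$. The Hamiltonian $K_s$ is supported in $\{1\leq|z|\leq R\}$, where $R=e^{1/(2\epsilon)}$. The flow of $f$ is
\[
\psi^a(z)=\exp(2i\epsilon a/|z|^2)\,z.
\]
The moment map is quadratic, so $|a_s(z)|\leq C|z|^2$ with $C$ independent of $\epsilon$. Hence, for $z$ in the cone over $T$, the point $\Phi_s(z)/|z|$ lies within $2C\epsilon$ of $Z$. Fix $\epsilon$ so small that it lies in $V$.

Let $\phi_j$ be the time one map of $\kappa(z/|z|)K_s(z)$. It is the identity on the cone over $B$, and it agrees with $\Phi_1$ on the cone over $T$. On the latter cone, $a_1=\beta'(f)m_{\xi_j}=0$. So \eqref{eq:flow} gives \eqref{eq:twist} with $b(r)=\beta(2\epsilon\log r)$.
\end{proof}

\section{Graded cobordisms}\label{sec:cob}

We need a form of Theorem~\ref{tm:EM} that prescribes both the topology of a cobordism and the grading on its ends. See \cite{DG} for a related use of that theorem.

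\begin{pr}\label{pr:cob}
Let $\Lambda_\pm\subset S^5$ be closed graded Legendrian surfaces, with $\Lambda_+$ possibly empty. Suppose a component of $\Lambda_-$ is loose in the complement of the others. Let $W$ be a compact connected oriented $3$-manifold with $\partial W=\Lambda_+\sqcup(-\Lambda_-)$, and put
\[
\widehat W=\bigl((0,1]\times\Lambda_-\bigr)\cup W\cup\bigl([2,\infty)\times\Lambda_+\bigr).
\]
There is a graded Lagrangian embedding $\widehat W\to\C^3\setminus\{0\}$ that outside a compact set is given by $(r,z)\mapsto rz$ and carries the given gradings.
\end{pr}
\begin{proof}
Let $E\subset\widehat W$ be the union of the two ends. Extend the map $(r,z)\mapsto rz$ from a neighborhood of $E$ to a self-transverse smooth immersion $f_0:\widehat W\to\C^3\setminus\{0\}$. Adding a local Whitney double point if necessary, we may assume that $f_0$ has an even number of double points.

Choose an oriented trivialization of $T\widehat W$. Then $df_0$ is a map to the space $\mathcal V$ of real $3$-frames in $\C^3$, which is homotopy equivalent to $SO(6)/SO(3)$. Let $\mathcal G$ be the space of pairs $(\Psi,\theta)$, where $\Psi$ is a Lagrangian frame and $\det\Psi\in e^{i\theta}\R_{>0}$. It is homotopy equivalent to $SU(3)$. Both $\mathcal V$ and $\mathcal G$ are $2$-connected. The map $\pi_3(\mathcal G)\to\pi_3(\mathcal V)$ is the composition
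\[
\pi_3(U(3))\to\pi_3(SO(6))\to\pi_3(SO(6)/SO(3)).
\]
The first arrow is onto because $SO(6)/U(3)\cong\C P^3$ has trivial $\pi_3$. The second is onto because $\pi_2(SO(3))=0$.

Near $E$, the differential $df_0$ and the given gradings define a map to $\mathcal G$. Here we use the compatibility of orientations. Since $\mathcal G$ is $2$-connected, this map extends to $(\Psi,\theta):\widehat W\to\mathcal G$. Since $W$ is connected, it has a handle decomposition relative to $\partial W$ with a single $3$-handle. On the complement of that handle, $\Psi$ and $df_0$ are homotopic in $\mathcal V$ relative to $E$. The obstruction to extending the homotopy lies in $\pi_3(\mathcal V)$. We remove it by changing $(\Psi,\theta)$ in the handle by an element of $\pi_3(\mathcal G)$.

Apply Gromov's relative $h$-principle for Legendrian immersions \cite[Chapter 16]{EMi} in the contactization $(\C^3\setminus\{0\})\times\R$. It yields an exact Lagrangian immersion $f$, equal to $f_0$ on $E$, such that $(f,df)$ is homotopic to $(f_0,\Psi)$ relative to $E$ through maps equipped with Lagrangian frames. Transporting $\theta$ along the homotopy, we obtain a grading of $f$ that extends the given one on $E$.

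By the Smale--Hirsch theorem, $f$ is regularly homotopic to $f_0$ relative to $E$. So, after a small compactly supported exact perturbation, $f$ is self-transverse with an even number of double points. Now Theorem~\ref{tm:EM} deforms $f$ to an embedding. The deformation is a compactly supported Lagrangian regular homotopy, so the grading follows it and is unchanged outside a compact set.
\end{proof}

\section{A filling of a loose sphere}\label{sec:fill}

The following is the local part of the construction in \cite{EEMS}. We give the details because we need its grading.

\begin{pr}\label{pr:fill}
There is a properly embedded graded Lagrangian $F\subset\C^3$, diffeomorphic to $\R^3\#(S^1\times S^2)$, that outside a compact set is the cone over a loose Legendrian sphere $S\subset S^5$.
\end{pr}
\begin{proof}
The symplectization of $J^1\R^2$, with the form $d(t(dz-y\,dx))$, is identified with $T^*(\R_{>0}\times\R^2)$ by $q=(t,x)$ and $p=(z,ty)$. The cylinder over the $1$-jet of a function $h(x)$ becomes the graph of $d(th)$. A contact embedding $J^1\R^2\to S^5$ lifts to a symplectic embedding of this contractible manifold into $\C^3\setminus\{0\}$ that takes cylinders to cones. So we may work in $T^*(\R_{>0}\times\R^2)$.

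Choose smooth functions as follows.
\begin{enumerate}
\item $\rho(t)$ equals $-1$ for $t\leq\frac12$, equals $1$ for $t\geq1$, and has positive derivative in between.
\item $\chi(\sigma)$ equals $0$ for $\sigma\leq0$, equals $1$ for $\sigma\geq1$, and has positive derivative in between.
\item $\nu(x)\geq0$ is a bump function supported in a small disk in $\{0<|x|<1\}$ near the unit circle. The set $\{\nu\geq1\}$ is a disk. The only critical point of $\nu$ in this set is a non-degenerate maximum $x_0$ with $\nu(x_0)=2$.
\end{enumerate}
Put $u(t,x)=\rho(t)-|x|^2$. For small $\epsilon>0$, define on $\{u\geq0\}$
\[
G_+=tu^{3/2},\qquad G_-=-tu^{3/2}\bigl(1-2\chi(\epsilon\log t)\nu(x)\bigr).
\]
Near $\{u=0\}$ we have $G_-=-G_+$ and $du\neq0$. So the graphs of $dG_\pm$ join smoothly there. They form a Lagrangian immersion of $\{(t,x,w)\mid w^2=u(t,x)\}\cong\R^3$.

Write $h(x)=(1-|x|^2)^{3/2}$. For large $t$, the immersion is the cylinder over the Legendrian sphere $S$ whose front has the sheets $z=h$ and $z=-h+2h\nu$. This is the stabilization of the standard unknot over the disk $\{\nu\geq1\}$. So $S$ is loose.

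The double points are the critical points of $\Delta=G_+-G_-$ in $\{u>0\}$. For $t\leq1$ there are none, since $\partial_t\Delta>0$. For $t\geq1$, put $\sigma=\epsilon\log t$ and
\[
e(\sigma,x)=2h(x)\bigl(1-\chi(\sigma)\nu(x)\bigr).
\]
Then $\Delta=te$, and the critical points are the solutions of
\begin{equation}\label{eq:crit}
e_x=0,\qquad e+\epsilon e_\sigma=0.
\end{equation}
Regard \eqref{eq:crit} as a system in $(\sigma,x)$. For $\epsilon=0$ its only solution is given by $x=x_0$ and $\chi(\sigma)=\frac12$. There $e_\sigma<0$ and $e_{xx}$ is positive definite, so the solution is non-degenerate. Outside the compact set $[0,1]\times\supp\nu$, the system does not depend on $\epsilon$. Hence it has exactly one solution for small $\epsilon$. At that solution,
\[
\Delta_{xx}=te_{xx}>0,\qquad\Delta_{tt}=\frac\epsilon t(e_\sigma+\epsilon e_{\sigma\sigma})<0.
\]
So there is a single double point. It is transverse, and $\Hess\Delta$ has two positive eigenvalues and one negative eigenvalue there.

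Let $\lambda^\pm_j$ be the eigenvalues of $\Hess G_\pm$, and grade the two sheets by
\[
\theta_+=\sum_j\arctan\lambda_j^+,\qquad\theta_-=\pi+\sum_j\arctan\lambda_j^-.
\]
As $u\to0$, one eigenvalue of $\Hess G_\pm$ tends to $\pm\infty$ and the others tend to $0$. So both functions tend to $\pi/2$, and together they grade the immersion.

To find the index of the double point, deform the pair $(\Hess G_+,\Hess G_-)$ to $(D,-D)$, where $D=\diag(1,1,-1)$, through pairs of symmetric matrices with invertible difference. At the end of the deformation, $\theta_+=\pi/4$, $\theta_-=3\pi/4$ and $\Pi_-=i\Pi_+$. Thus the index is
\[
\frac1\pi\Bigl(\frac\pi4-\frac{3\pi}4+\frac{3\pi}2\Bigr)=1.
\]
Lemma~\ref{lm:surg} now gives an embedded graded Lagrangian $F$. It is obtained from $\R^3$ by surgery on two points, and it is orientable because it is graded. So $F\cong\R^3\#(S^1\times S^2)$.
\end{proof}

\section{From monodromy to flux}\label{sec:flux}

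The next proposition compares the deformations of a Lagrangian in a Weinstein neighborhood, as in Chekanov's method of versal deformations \cite{Ch}.

\begin{pr}\label{pr:flux}
Let $L\subset X$ be a closed Lagrangian preserved by $\phi_1,\phi_2\in\Ham(X)$, and write $h_j=\phi_j|_L$. Let $\alpha_1,\alpha_2,\tau$ be closed $1$-forms on $L$ such that
\begin{equation}\label{eq:mon}
h_j^*[\tau]=[\tau],\qquad h_j^*[\alpha_i]=[\alpha_i]+\delta_{ij}[\tau].
\end{equation}
Suppose $\tau$ has a non-zero period on a loop that is contractible in $X$. Fix a Weinstein neighborhood of $L$. Then for all sufficiently small $b_1,b_2>0$ with irrational ratio, the graph of $b_1\alpha_1+b_2\alpha_2$ has dense flux.
\end{pr}
\begin{proof}
We may take the neighborhood to be fiberwise convex. Then the graphs of cohomologous closed forms in it are Hamiltonian isotopic. Let $\lambda$ be the tautological $1$-form. Near $L$, the form $\phi_j^*\lambda-\lambda$ is closed and vanishes on $L$, so it is exact. If $\alpha$ is a $C^1$-small closed form, $\phi_j^{-1}$ takes the graph of $\alpha$ to the graph of another closed form. Comparing the periods of $\lambda$ on the two graphs shows that this form has class $h_j^*[\alpha]$.

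Let $L_s$ be the graph of $b_1\alpha_1+b_2\alpha_2+s\tau$. By the preceding paragraph and \eqref{eq:mon}, there is a $\delta>0$ such that whenever $b_1,b_2,|s|<\delta$,
\begin{equation}\label{eq:step}
L_{s+b_j}\in\Orb(L_s),\qquad j=1,2.
\end{equation}
Fix $b_1,b_2\in(0,\delta)$ with irrational ratio, and let $s\in(\Z b_1+\Z b_2)\cap(-\delta,\delta)$. Write $s$ as a sum of terms $\pm b_j$, and order them as follows. As long as terms of both signs remain, take a positive term if the partial sum is at most $0$, and a negative term otherwise. After that, the partial sums move monotonically to $s$. All partial sums lie in $(-\delta,\delta)$, so \eqref{eq:step} gives $L_s\in\Orb(L_0)$. These values of $s$ are dense.

It remains to prove countability. By assumption, $L_s$ bounds a disk whose area is a non-constant affine function of $s$. If $L_s\in\Orb(L_0)$, this area lies in the countable group $\omega(H_2(X,L_0;\Z))$.
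\end{proof}

\section{Proof of the Maslov zero theorems}\label{sec:proof}

We first assemble two models in $\C^3$.

\begin{pr}\label{pr:model}
There are a closed graded Lagrangian $P\subset\C^3$ diffeomorphic to $Q$, and a graded Lagrangian $P\subset\C^3$ diffeomorphic to $\R^3\#Q$ and equal to $\R^3$ outside a compact set, each with the following property. There are $\phi_1,\phi_2\in\Ham(\C^3)$ preserving $P$ and compactly supported closed $1$-forms $\alpha_1,\alpha_2,\tau$ on $P$, with $\tau$ not exact, such that \eqref{eq:mon} holds in $H^1_c(P;\R)$.
\end{pr}
\begin{proof}
Let $B,R,b,\phi_j$ be as in Proposition~\ref{pr:twist}. The complement of a point in $S^5$ is contactomorphic to $J^1\R^2$. So, using a contact dilation, we can place a copy of $T$ in a Darboux chart inside $B$. Stabilize the copy in $B$ and call the result $T'$. It is loose in the complement of $T$. Its Maslov class vanishes, since that of $T$ does. Fix gradings of $T$ and $T'$. Let $F$ and $S$ be as in Proposition~\ref{pr:fill}, and give $S$ the grading induced by $F$.

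Let $W_1$ be $T^2\times[0,1]$ with an open ball removed. Orient it, and identify its boundary with $T\sqcup T'\sqcup(-S)$. Proposition~\ref{pr:cob} gives a graded cobordism $C_1$ from $S$ to $T\sqcup T'$.

For the closed model, let $W_2$ be $T^2\times[0,1]$ with the opposite orientation and the same identifications of the boundary tori, and take $\Lambda_+=\emptyset$. For the other model, remove a ball from $W_2$ and take $\Lambda_+=\R^3\cap S^5$. Proposition~\ref{pr:cob} gives a graded cobordism $C_2$ from $T\sqcup T'$ to $\Lambda_+$.

Dilations preserve graded Lagrangians and cones. Rescale $F$, $C_1$ and $C_2$ so that their non-conical parts lie at separated radii, in this order. Then join them along the common cones. We obtain an embedded graded Lagrangian $P$, and we may arrange that in $\{\frac12\leq|z|\leq2R\}$ it is the cone over $T\sqcup T'$. The two copies of $T^2\times[0,1]$ form a $3$-torus, so $P$ has the stated diffeomorphism type.

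By Proposition~\ref{pr:twist}, $\phi_j$ preserves $P$. Its restriction $h_j$ is given by \eqref{eq:twist} on the tube $[1,R]\cdot T$ and is the identity elsewhere. Let $\tau$ equal $db$ on the tube and zero elsewhere. Then $h_j^*\tau=\tau$. As $T$ does not separate $P$, the form $\tau$ is not exact.

The coordinate circles $c_1,c_2$ of $T$ are coordinate circles of the $3$-torus, so they are independent in $H_1(P;\R)$. Choose closed forms $\alpha_i$ with $\int_{c_j}\alpha_i=\delta_{ij}$. They can be taken with compact support, because the end of $P$, if there is one, is simply connected. Near the tube we have $\alpha_i=dx_i+dk_i$ for a function $k_i$. Hence
\[
h_j^*\alpha_i-\alpha_i=\delta_{ij}\tau+d(k_i\circ h_j-k_i),
\]
and $k_i\circ h_j-k_i$ extends by zero to a compactly supported function on $P$. This proves \eqref{eq:mon}.
\end{proof}

Let $N$ be a point if $n=3$, and let $N=S^{n-3}$ if $n>3$. Let $D^3$ be the open unit ball of $\R^3$. Embed $N\times D^3$ in $\R^n$ as a tubular neighborhood of a standard copy of $N$. The cotangent lift is a symplectic embedding
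\begin{equation}\label{eq:lift}
T^*N\times T^*D^3\longrightarrow T^*\R^n=\C^n.
\end{equation}
It preserves the vertical distributions, and hence the Maslov classes, which can be computed with respect to them.

By a dilation, we may assume that the closed model, or the part of the other model that differs from $\R^3$, lies in a small ball $\{|z|<r\}\subset T^*D^3$. We assume the same of the supports of the forms and Hamiltonians in Proposition~\ref{pr:model}. Multiply these Hamiltonians by a cutoff function on $T^*N$ that equals $1$ near the zero section $N$. The resulting Hamiltonians have compact support in an arbitrarily small neighborhood of $N\times\{|z|\leq r\}$. Their time one maps preserve $N\times P$ and act on it by $\mathrm{id}\times h_j$.

\begin{proof}[\textbf{Proof of Theorem~\ref{tm:A}}]
Take the closed model. The image of $N\times P$ under \eqref{eq:lift} has vanishing Maslov class. With the pullbacks of $\alpha_1,\alpha_2,\tau$, it satisfies the hypotheses of Proposition~\ref{pr:flux}. The Lagrangian furnished by that proposition is Lagrangian isotopic to $N\times P$, so its Maslov class also vanishes.
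\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{tm:B}}]
Shrinking $U$, we may assume that it is a Darboux ball in which $M$ is $\R^n\cap U$. Place $N\times D^3$ in a compact subset of $\R^n\cap U$. Take the second model, with $r$ so small that the construction takes place in $U$. Let $L'$ be obtained from $M$ by replacing $N\times D^3$ with $N\times(P\cap T^*D^3)$.

Pull back $\alpha_1,\alpha_2,\tau$ and extend them by zero to $L'$. Since \eqref{eq:mon} holds with compact supports on $P$, it holds on $L'$. Moreover, $\tau$ has a non-zero period on a loop in $U$. So Proposition~\ref{pr:flux} gives a Lagrangian $L$ with dense flux that is Lagrangian isotopic to $L'$. If $b_1,b_2$ are small enough, $L$ agrees with $M$ outside $U$.

It remains to compare $\mu_{L'}$ and $\mu_M$. Let $M^\circ$ be the complement in $M$ of $N\times\{|q|\leq r\}$. It is an open subset of both $M$ and $L'$. The Maslov class of $L'\cap U\subset\C^n$ vanishes on $M^\circ\cap U$ and on $N\times(P\cap T^*D^3)$. These two open sets cover $L'\cap U$ and have connected intersection. So the class vanishes on $L'\cap U$.

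Since $N$ has codimension three, $M^\circ\cap U$ is connected, and so $H_1(U,M^\circ\cap U)=0$. By the relative Mayer--Vietoris sequence, the map
\[
H_2(X,M^\circ)\oplus H_2(U,L'\cap U)\longrightarrow H_2(X,L')
\]
is onto. The Maslov class vanishes on the second summand, so the image of $\mu_{L'}$ is its image on $H_2(X,M^\circ)$. The same argument applies to $M$, and the two Maslov classes agree on $H_2(X,M^\circ)$.
\end{proof}

\section{Calculation of a flux group}\label{sec:calc}

\begin{proof}[\textbf{Proof of Theorem~\ref{tm:C}}]
Let $q,p\in\R^k/\Z^k$ be coordinates on $(T^2)^k$. Regard $\C P^1$ as the reduction of $\{\pi|z|^2=1\}\subset\C^2$, and $\C P^2$ as the reduction of $\{\pi|Z|^2=A\}\subset\C^3$. Let $z_0=\sqrt{(A-1)/\pi}$, and define
\[
\Sigma=\bigl\{\bigl([\bar z_1:\bar z_2],[z_0:z_1:z_2]\bigr)\bigm|\pi(|z_1|^2+|z_2|^2)=1\bigr\}.
\]
This is an embedded $3$-sphere because $z_0\neq0$. The forms on $\C P^2$ and $\C P^1$ pull back to the restriction of the standard form of $\C^2$ and to its negative, respectively. So $\Sigma$ is Lagrangian. For $c\in\R^k$ put
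\[
L_c=\{p=c\}\times\Sigma,\qquad L=L_0.
\]
The map $H_1(L;\Z)\to H_1(X;\Z)$ is injective. Write $\Gamma=\Z+2A\Z$.

We first show that $L_c\in\Orb(L)$ for $c\in\Gamma^k$. Let $SU(3)$ act on $X$ through the factor $\C P^2$, and take $\xi=2\pi i\diag(-2,1,1)$. Since
\[
\exp(t\xi)[z_0:z_1:z_2]=[z_0:e^{6\pi it}z_1:e^{6\pi it}z_2],
\]
the loop $\exp(t\xi)$ preserves $\Sigma$. On $\Sigma$, its Hamiltonian has the constant value
\[
m_\xi=\pi(-2z_0^2+|z_1|^2+|z_2|^2)=3-2A.
\]
Choose a homotopy $g_s:\R/\Z\to SU(3)$ from the constant loop to $g_1(t)=\exp(t\xi)$. Apply Lemma~\ref{lm:gauge} with $f=q_j$, whose flow is translation in $p_j$. By \eqref{eq:flow},
\[
\Phi_1(q,p,y)=\bigl(q,\ p+m_\xi(y)e_j,\ \exp(q_j\xi)y\bigr),\qquad y\in\C P^1\times\C P^2.
\]
Thus $\Phi_1(L_c)=L_{c+(3-2A)e_j}$. Since also $L_{c+e_j}=L_c$, the claim follows.

Whenever $L_c\in\Orb(L)$, the path $L_{tc}$, $t\in[0,1]$, followed by a Hamiltonian isotopy back to $L$, is a loop. Up to an overall sign, its flux is $c$. So
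\begin{equation}\label{eq:incl}
\Gamma^k\subset\{c\mid L_c\in\Orb(L)\}\subset\mathcal F(L).
\end{equation}

Conversely, a Lagrangian loop based at $L$ defines a map $v:E\to X$, where $E$ is a bundle over the circle with fiber $L$. The monodromy of $E$ acts trivially on $H_1(L;\Z)$, because this group injects into $H_1(X;\Z)$. So the cylinder swept out by an integral $1$-cycle $\gamma$ can be closed up by a $2$-chain in $L$. We obtain a class $C\in H_2(E;\Z)$, and the flux on $\gamma$ is $\omega(v_*C)$.

The bundle $v^*TX$ is the complexification of the vertical tangent bundle of $E$. So its first Chern class is torsion, and $c_1(v_*C)=0$. Let $d_1$ and $d_2$ be the degrees of $v_*C$ in $\C P^1$ and $\C P^2$. Then $2d_1+3d_2=0$, so $d_2$ is even. Therefore
\[
\omega(v_*C)\in\Z+d_1+Ad_2\subset\Gamma.
\]
This proves $\mathcal F(L)\subset\Gamma^k$, so both inclusions in \eqref{eq:incl} are equalities.

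If $A$ is irrational, $\Gamma$ is countable and dense in $\R$. The isotopy $s\mapsto L_{se_1}$ then shows that $L$ has dense flux.
\end{proof}

\end{document}
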